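\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tb}{\bar\theta}
\newcommand{\lb}{\bar\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Nearly K\"ahler Structures on Weighted Projective Spaces}
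\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the weighted projective space $\CP^3(w_1,w_2,w_3,w_4)$ carries a nearly K\"ahler orbifold structure whenever $w_1+w_2=w_3+w_4$. The weights $(p,q,p,q)$ give, for all $p$ and $q$, the cones with holonomy $G_2$ whose existence was conjectured by Acharya and Witten. The metrics come from a closed system of structure equations, in which the curvature of the Hermitian connection is the Hessian of an algebraic function on $\su_3$. They are obtained by deforming the homogeneous structure of $\CP^3$ together with the Hopf flow on $S^7$.
\end{abstract}

\maketitle

\section{Introduction}

Six-dimensional nearly K\"ahler manifolds, first studied by Gray \cite{gray}, are the links of the Riemannian cones with holonomy contained in $G_2$ \cite{baer}. They therefore describe the conical singularities which a $G_2$-metric can have. Four simply connected examples are homogeneous: $S^6$, $S^3\times S^3$, $\CP^3$ and the flag manifold $F(1,2)$ \cite{but}. The first inhomogeneous ones are due to Foscolo and Haskins \cite{fh}, and Zhou \cite{zhou} has recently constructed infinitely many by gluing.

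The homogeneous examples cannot be deformed. Moroianu and Semmelmann \cite{ms} proved that $S^3\times S^3$ and $\CP^3$ have no infinitesimal deformations, and Foscolo \cite{fos} showed that those which they found on $F(1,2)$ are obstructed.

M-theory nevertheless predicts that $\CP^3$ belongs to an infinite family. The cone over it describes two intersecting D6-branes. By replacing these with stacks of $p$ and $q$ branes, Atiyah and Witten \cite{atw} and Acharya and Witten \cite{acw} were led in 2001 to the conjecture that the cone over the weighted projective space $\CP^3(p,p,q,q)$ carries a conical metric with holonomy $G_2$. Equivalently, this orbifold should be nearly K\"ahler. These cones are the basic local models for chiral fermions in M-theory. To our knowledge, the best result so far is perturbative: Zhou reports in the introduction of \cite{zhou} that a companion paper gives a positive answer when $p/q$ is sufficiently close to $1$.

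We prove the conjecture for all $p$ and $q$ (Corollary \ref{aw}). More generally, \emph{the orbifold $\CP^3(w_1,w_2,w_3,w_4)$ is nearly K\"ahler for all positive integers with $w_1+w_2=w_3+w_4$} (Theorem \ref{main}). The weights may even be real, if the result is read as a transverse structure for the corresponding linear flow on $S^7$. So the rigid structure of $\CP^3$ does move, in a two-parameter family, once the Hopf flow is allowed to move with it. The quotients are smooth only for equal weights, and we make no claim of uniqueness.

No partial differential equation has to be solved. We look for nearly K\"ahler structures carrying a trace-free Hermitian endomorphism $Y$ whose derivative is determined by a Killing vector field. It turns out that the structure equations close up if the curvature of the Hermitian connection is the Hessian of
\[
\Phi(Y)=\tfrac32\tr Y^2+\frac1{(y_1-y_2)(y_1-y_3)},
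\]
where $y_1$ is the largest of the eigenvalues $y_i$ of $Y$. The pole of $\Phi$ acts as a barrier which keeps the curvature bounded on every solution.

The idea comes from K\"ahler geometry. Our equation for $Y$ is modelled on the Hamiltonian $2$-forms of Apostolov, Calderbank and Gauduchon \cite{acg}, and the second term of $\Phi$ is of the kind which occurs in their orthotoric metrics. Bryant \cite{bk} used closed structure equations to find Bochner--K\"ahler metrics on weighted projective spaces. The new point is that such a system is compatible with the nearly K\"ahler torsion.

After the preliminaries of Section 2, we introduce the system in Section 3 and check its integrability (Proposition \ref{closed}). In Section 4 we show that the solutions through a two-parameter family of initial values are realized transversally to linear flows on $S^7$ (Proposition \ref{sphere}). In Section 5 we compute the weights of these flows and find that all admissible weights occur.

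\section{Preliminaries on nearly K\"ahler structures}

An $\SU_3$-structure $(\omega,\psi^+,\psi^-)$ in dimension six is \emph{nearly K\"ahler} if
\begin{equation}\label{nk}
d\omega=3\psi^+,\qquad d\psi^-=-2\,\omega\wedge\omega .
\end{equation}
Its metric $g$ then satisfies $\Ric=5g$. If $\xi$ is a nowhere vanishing vector field on a $7$-manifold, a \emph{transverse} nearly K\"ahler structure is a triple of $\xi$-basic forms which induces a nearly K\"ahler structure on the local leaf spaces. When $\xi$ generates a circle action, this is a nearly K\"ahler structure on the quotient orbifold.

Elements of $\CM^3$ are columns, $e_1,e_2,e_3$ is the standard basis, and $a^*=\bar a^T$. The trace-free part of a matrix $X$ is $X^\circ$. The cross product is complex bilinear, and for vector-valued forms it is given by $(\alpha\times\beta)_i=\sum\varepsilon_{ijk}\alpha_j\wedge\beta_k$. We normalize the tautological $\CM^3$-valued form $\theta$ on the $\SU_3$-frame bundle by
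\begin{equation}\label{forms}
g=4\sum|\theta_i|^2,\qquad \omega=2iT,\qquad \psi^++i\psi^-=-8i\,\theta_{123},
\end{equation}
where $T=\sum\theta_i\wedge\tb_i$ and $\theta_{123}=\theta_1\wedge\theta_2\wedge\theta_3$.

Let $\kappa$ be an $\su_3$-valued connection form, $D$ its exterior covariant derivative and $\Omega=d\kappa+\kappa\wedge\kappa$ its curvature. If
\begin{equation}\label{tors}
D\theta:=d\theta+\kappa\wedge\theta=\tb\times\tb ,
\end{equation}
then $dT=6(\tb_{123}-\theta_{123})$ and $d\theta_{123}=-T\wedge T$, which is (\ref{nk}). The torsion of $\kappa$ is totally skew-symmetric. Hence $\kappa$ is the canonical Hermitian connection, and its geodesics are those of $g$.

Conversely, the Hermitian connection of a nearly K\"ahler structure satisfies (\ref{tors}), and its curvature has the form
\begin{equation}\label{curv}
\Omega=R(\theta\wedge\theta^*),\qquad R(X)=3X^\circ+W(X),
\end{equation}
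where $W$ is of \emph{Calabi--Yau type} (see \cite{b6} and \cite[\S2]{ms}). This means that $W$ is an endomorphism of $\mathfrak{gl}_3(\CM)$ which preserves Hermitian matrices, kills the identity, and for which $\tr\bigl(W(ab^*)\,cd^*\bigr)$ is symmetric in $a,c$ and in $b,d$. Up to a constant factor, $W$ is the Weyl tensor of $g$, and thus the curvature tensor of the cone.

We shall use the following classical result, see \cite[Appendix]{bk} and \cite{fs}.

\begin{theorem}[Cartan]\label{cartan}
Let $\g$ be a finite-dimensional vector space and $\cX$ an open subset of another one. Consider the equations
\[
de=C_f(e\wedge e),\qquad df=V_e(f)
\]
for a $\g$-valued coframe $e$ on a manifold $P$ and a map $f:P\to\cX$. Here $C$ and the vector fields $V_a$ are real analytic on $\cX$, and $V_a$ is linear in $a\in\g$. Assume that $d^2e=0$ and $d^2f=0$ are formal consequences of the equations.
\begin{enumerate}
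\item Every $x\in\cX$ is the value $f(p)$ of a local solution. This is obtained by integrating ordinary differential equations along rays from $p$, so its size is bounded below when $x$ stays in a compact set.
\item If two solutions satisfy $f(p)=f'(p')$, there is a unique germ of isomorphism taking $p$ to $p'$.
\item The \emph{symmetries} of a solution, i.e.\ the vector fields preserving $e$ and $f$, form a locally constant sheaf of Lie algebras. Evaluation at $p$ identifies its stalk with $\ker df_p$.
\end{enumerate}
\end{theorem}

\section{A closed system of structure equations}

For a Hermitian $3\times3$ matrix $Y$ whose largest eigenvalue $y_1$ is simple, we put
\[
H(Y)=\frac1{(y_1-y_2)(y_1-y_3)},\qquad \Phi(Y)=\tfrac32\tr\,(Y^\circ)^2+H(Y).
\]
These functions are real analytic. They are invariant under conjugation and under addition of multiples of the identity. Let $\cU$ be the set of such $Y$ with trace zero. For $Y\in\cU$ we denote by $M$ the gradient of $\Phi$, and by $R$ and $W$ the Hessians of $\Phi$ and $H$, extended complex linearly:
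\begin{gather*}
\tr(MX)=d\Phi(X),\qquad \tr\bigl(W(X)X'\bigr)=d^2H(X,X'),\\
R(X)=3X^\circ+W(X).
\end{gather*}
The matrix $M$ is Hermitian and trace-free.

\begin{lemma}\label{hess}
The tensor $W$ is of Calabi--Yau type, and $d^3H(a_1b_1^*,a_2b_2^*,a_3b_3^*)$ is symmetric in the $a_i$ and in the $b_i$. Moreover,
\begin{equation}\label{comm}
[R(X),Y]=[X,M]\qquad\text{for all } X.
\end{equation}
\end{lemma}

\begin{proof}
The function $H$ is the residue at $z=y_1$ of $h=\det G$, where $G=(z-Y)^{-1}$. We have $d^2h(X,X')=h\,\bigl(\tr (GX)\tr (GX')+\tr (GXGX')\bigr)$, so
\[
d^2h(ab^*,cd^*)=h\,\bigl((b^*Ga)(d^*Gc)+(b^*Gc)(d^*Ga)\bigr).
\]
This is symmetric in $a,c$ and in $b,d$. Taking residues gives the symmetry of $d^2H$, and differentiating gives that of $d^3H$. Translation invariance shows that $W$ kills the identity. Finally, $[M,Y]=0$ by conjugation invariance, and (\ref{comm}) is the derivative of this identity.
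\end{proof}

Let $\g=\su_3\oplus\CM^3$ and $\cX=\cU\times\CM^3$. We consider the following system for a coframe $e=(\kappa,\theta)$ and a map $f=(Y,\lambda)$:
\begin{equation}\label{sys}
\begin{aligned}
D\theta&=\tb\times\tb, &\qquad DY&=(\lambda\theta^*+\theta\lambda^*)^\circ,\\
\Omega&=R(\theta\wedge\theta^*), &\qquad D\lambda&=-M\theta+2\,\lb\times\tb .
\end{aligned}
\end{equation}
Here $DY=dY+[\kappa,Y]$ and $D\lambda=d\lambda+\kappa\lambda$. The chain rule gives
\begin{equation}\label{dm}
DM=R(\lambda\theta^*+\theta\lambda^*).
\end{equation}

\begin{proposition}\label{closed}
The system (\ref{sys}) satisfies the hypothesis of Theorem \ref{cartan}.
\end{proposition}

\begin{proof}
We have to check that the equations imply $D^2\theta=\Omega\wedge\theta$, $D\Omega=0$, $D^2Y=[\Omega,Y]$ and $D^2\lambda=\Omega\lambda$.

(a) We have $D(\tb\times\tb)=2(\theta\times\theta)\times\tb=-4\,T\wedge\theta$. On the other hand, $3(\theta\wedge\theta^*)^\circ\wedge\theta=-4\,T\wedge\theta$, and $W(\theta\wedge\theta^*)\wedge\theta=0$ by the symmetry of $W$.

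(b) The form $D(\theta\wedge\theta^*)$ is $2(\tb_{123}-\theta_{123})$ times the identity, so it is killed by $R$. The remaining term of $D\Omega$ is $d^3H(\lambda\theta^*+\theta\lambda^*,\theta\wedge\theta^*,\cdot)$. Each of its two summands is skew-symmetric in two arguments in which $d^3H$ is symmetric, so it vanishes.

(c) Differentiating $\lambda\theta^*+\theta\lambda^*$ gives $[\theta\wedge\theta^*,M]+S+S^*$, where
\[
S=2(\lb\times\tb)\wedge\theta^*+(\tb\times\tb)\lambda^* .
\]
Write $\tb\times\tb=2\beta$, so that $\tb_l\wedge\tb_j=\sum\varepsilon_{ljm}\beta_m$. The entries of the first summand of $S$ are $2\delta_{ij}\sum\lb_k\beta_k-2\beta_i\lb_j$, and those of the second are $2\beta_i\lb_j$. Hence $S^\circ=0$, and $D^2Y=[\theta\wedge\theta^*,M]=[\Omega,Y]$ by (\ref{comm}).

(d) We compute
\begin{align*}
D^2\lambda=&-DM\wedge\theta-M(\tb\times\tb)-2(\bar M\tb)\times\tb\\
&+4(\lambda\times\theta)\times\tb+2\,\lb\times(\theta\times\theta).
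\end{align*}
Since $\bar M=M^T$, the second and third terms add up to $-(\tr M)\,\tb\times\tb=0$. By (\ref{dm}) and the symmetry of $W$, the other three are
\begin{align*}
-DM\wedge\theta&=W(\theta\wedge\theta^*)\lambda+3T\lambda-\theta\wedge(\theta^*\lambda)-4\,\theta\wedge(\lambda^*\theta),\\
4(\lambda\times\theta)\times\tb&=4\,\theta\wedge(\theta^*\lambda)-4T\lambda,\\
2\,\lb\times(\theta\times\theta)&=4\,\theta\wedge(\lambda^*\theta).
\end{align*}
Their sum is $W(\theta\wedge\theta^*)\lambda+3\,\theta\wedge(\theta^*\lambda)-T\lambda=\Omega\lambda$.
\end{proof}

The vector fields dual to $\kappa$ define an action of $\su_3$, under which $\theta$, $\kappa$, $Y$ and $\lambda$ transform in the standard way. Every local solution therefore extends to the $\SU_3$-frame bundle of a six-dimensional ball. By (\ref{tors}), this ball is nearly K\"ahler.

Let $Z$ be a symmetry of a solution, and let $B=\kappa(Z)$ and $v=\theta(Z)$. Cartan's formula gives the linear equations
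\begin{equation}\label{kill}
Dv=B\theta-2\,\bar v\times\tb,\qquad DB=-R(v\theta^*-\theta v^*).
\end{equation}

\begin{lemma}\label{energy}
The pair $(B,v)=(-iM,i\lambda)$ satisfies (\ref{kill}). The function $I=|\lambda|^2+\Phi(Y)$ is constant on every connected solution, and its level sets in $\cX$ are compact.
\end{lemma}

\begin{proof}
The first claim restates (\ref{dm}) and the equation for $D\lambda$. Next,
\[
d|\lambda|^2=-\lambda^*M\theta-\theta^*M\lambda=-\tr(M\,DY)=-d\Phi .
\]
With $s=y_1-y_2>0$ and $t=y_1-y_3>0$ we have
\begin{equation}\label{phi}
\Phi=s^2-st+t^2+\frac1{st},
\end{equation}
which is a positive proper function on the open quadrant.
\end{proof}

The function (\ref{phi}) is strictly convex. Its minimum is attained at $s=t=1$, that is, at $Y_0=\frac13\diag(2,-1,-1)$. In particular $M(Y_0)=0$.

\begin{lemma}\label{hom}
The frame bundle $P_0$ of the homogeneous nearly K\"ahler $\CP^3$ is a solution of (\ref{sys}), with $\lambda=0$ and $Y$ conjugate to $Y_0$.
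\end{lemma}

\begin{proof}
The isotropy group of $\CP^3=\SO_5/\U_2$ acts as the stabilizer $\U_2\subset\SU_3$ of $Y_0$, and the Hermitian connection is the canonical homogeneous one \cite[\S5]{ms}. So $Y_0$ defines a parallel tensor $Y$, and the equations for $D\theta$, $DY$ and $D\lambda$ hold. The curvature is of the form (\ref{curv}) for some $\U_2$-invariant tensor $W'$ of Calabi--Yau type, and $[3X+W'(X),Y_0]=0$ for all $X$. By (\ref{comm}), the Hessian of $H$ at $Y_0$ has the same properties. The $\U_2$-invariant tensors of Calabi--Yau type form a line, namely the zonal harmonics of bidegree $(2,2)$. The commutator condition singles out one point of this line, so the two tensors agree.
\end{proof}

\section{The global structure of the solutions}

\subsection{Marked solutions}
The dimension of the algebra of symmetries depends on the solution, and it jumps precisely in the case of Acharya and Witten. To treat all cases together, we add a two-dimensional algebra of symmetries to the data.

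Let $\ft\subset\su_3\subset\g$ be the diagonal subalgebra. A \emph{marked solution} is a connected solution $P$ with a linear injection of $\ft$ into its symmetries, whose image is abelian and equal to its own centralizer in the sheaf of symmetries. Evaluating $e$ on these vector fields gives a map $k:P\to\Hom(\ft,\g)$, and we write $k(\tau)=(B_\tau,v_\tau)$. Put
\[
\tilde f=(f,k):P\longrightarrow\tilde\cX:=\cX\times\Hom(\ft,\g).
\]
The equations (\ref{sys}) and (\ref{kill}) take the form $d\tilde f=V_e(\tilde f)$ for vector fields $V_a$ on $\tilde\cX$, linear in $a\in\g$. They are complete, by Lemma \ref{energy} and the linearity of (\ref{kill}). Those with $a\in\su_3$ generate the natural action of $\SU_3$.

Let $\cU_d$ be the set of matrices $\diag(y_1,y_2,y_3)\in\cU$ with $y_1>y_2$ and $y_1>y_3$. We identify it with the quadrant $\{s,t>0\}$. For $Y\in\cU_d$ let $z_Y=(Y,0,\iota)$, where $\iota:\ft\to\g$ is the inclusion. Let $Z_Y$ be the set of points which can be reached from $z_Y$ along the flows of the $V_a$.

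\begin{lemma}\label{orbit}
The set $Z_Y$ is a connected immersed submanifold of dimension $12$, and each of its points is a value of $\tilde f$ on a marked solution. At $z=(x,k)\in Z_Y$, the map $a\mapsto V_a(z)$ has image $T_zZ_Y$ and kernel $k(\ft)$.
\end{lemma}

\begin{proof}
Take a solution with $f(p)=(Y,0)$. Then $\ft\subset\ker df_p$, so every $\tau\in\ft$ is the value at $p$ of a symmetry $Z_\tau$. For any symmetry $Z$ we have $Z\cdot e(Z_\tau)=e([Z,Z_\tau])$, and $[Z,Z_\tau]$ vanishes if it vanishes at one point. By (\ref{kill}), the derivative of $e(Z_\tau)$ at $p$ in the direction $(A,u)\in\g$ is $(-[A,\tau],\tau u)$. This is zero for all $\tau$ exactly when $(A,u)\in\ft$. Hence the $Z_\tau$ form a marking, and $\tilde f(p)=z_Y$.

By Theorem \ref{cartan}, a marked solution can be continued along any flow line of any $V_a$. So every point of $Z_Y$ is a value of a marked solution, whose germ is unique. The kernel of $d\tilde f$ consists of the values of the symmetries which commute with the marking, so it is $k(\ft)$. The local images of the maps $\tilde f$ are therefore $12$-dimensional submanifolds whose tangent spaces are spanned by the $V_a$. They form an atlas of $Z_Y$.
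\end{proof}

\subsection{Compactness and stability}
The action of $\SU_3$ and the fields $V_a$ lift to the universal cover $\tilde Z_Y$ of $Z_Y$. The next proof is the transverse form of Myers' theorem, cf.\ \cite{hebda}.

\begin{lemma}\label{myers}
The manifold $\tilde Z_Y$ is compact.
\end{lemma}

\begin{proof}
Call a path in $\tilde Z_Y$ \emph{horizontal} if it is an integral curve of $V_{(0,u)}$ for a piecewise continuous time-dependent $u\in\CM^3$, and define its length as $\int2|u|$. Locally, such a path comes from the horizontal lift of a curve of the same length in a nearly K\"ahler ball. Geodesics correspond to constant $u$.

Fix $z,z'\in\tilde Z_Y$. Since $\SU_3$ permutes the fields $V_{(0,u)}$, some horizontal path joins $z$ to the $\SU_3$-orbit of $z'$. Let $L$ be the infimum of the lengths of such paths. By Lemma \ref{energy} and Theorem \ref{cartan}(1), the nearly K\"ahler balls can be chosen convex and of uniform radius. A path of length at most $L+1$ can thus be replaced by a broken geodesic with a bounded number of pieces, without increasing its length or changing the orbit of its end point. These broken geodesics form a compact family, so $L$ is attained.

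Continue the local solution along a shortest path. We obtain a curve in an incomplete nearly K\"ahler manifold. Every nearby curve with the same end points lifts to a horizontal path from $z$ to the orbit of $z'$, so it has length at least $L$. Our curve is therefore a geodesic. Since $\Ric=5g$, the second variation formula gives $L\le\pi$. Thus $\tilde Z_Y$ is the image of the compact set $\SU_3\times\{2|u|\le\pi\}$ under the map $(h,u)\mapsto\exp(V_{(0,u)})(z)\cdot h$.
\end{proof}

\begin{lemma}\label{reeb}
Let $Y_*\in\cU_d$. For $Y\in\cU_d$ close to $Y_*$ there are $\SU_3$-equivariant coverings $j_Y:\tilde Z_{Y_*}\to Z_Y$, which depend continuously on $Y$ as smooth maps into $\tilde\cX$.
\end{lemma}

\begin{proof}
This is Reeb's stability argument. Fix invariant scalar products. Let $N$ be a small disc bundle in the normal bundle of the immersion $\tilde Z_{Y_*}\to\tilde\cX$. The normal exponential map $N\to\tilde\cX$ is an equivariant local diffeomorphism, and we pull back the $V_a$ to $N$. At a point of $N$ lying over $(x,k)$, the vectors $V_a$ with $a\perp k(\ft)$ span a $12$-plane transverse to the fibre. These planes form a connection on $N$.

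If $Y$ is close to $Y_*$, then $z_Y$ has a preimage $n_Y\in N$ close to the zero section and depending smoothly on $Y$. Parallel transport of $n_Y$ stays in the preimage of $Z_Y$. By Lemma \ref{orbit}, this preimage is an integral manifold of the connection. The base is compact and simply connected, so for $Y$ close enough to $Y_*$ parallel transport defines a section of $N$, depending smoothly on $Y$. Its image is tangent to all the $V_a$, hence invariant under $\SU_3$. Composing with the exponential map gives an equivariant local diffeomorphism $j_Y$ into $Z_Y$. It is a covering because $\tilde Z_{Y_*}$ is compact.
\end{proof}

\subsection{Transverse structures on $S^7$}
Let $T^3$ be the group of unitary matrices $\diag(\zeta_1,\ldots,\zeta_4)$ with $\zeta_1\zeta_2=\zeta_3\zeta_4$, and let $\ft^3$ be its Lie algebra. This group is generated by the Hopf circle and a maximal torus of $\Sp_2$. For $w\in\RM^4$ we write $\xi_w$ for the vector field $(iw_1z_1,\ldots,iw_4z_4)$ on $S^7\subset\CM^4$. It belongs to $\ft^3$ if and only if $w_1+w_2=w_3+w_4$.

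Let $\hat P\to S^7$ be the pull-back of $P_0\to\CP^3$. It is a principal $\SU_3$-bundle, so $\hat P$ is $2$-connected. The torus $T^3$ acts freely on $\hat P$ and commutes with $\SU_3$. The quotient
\[
Z_0:=\hat P/T^3=P_0/T^2
\]
is simply connected, where $T^2$ is the maximal torus of $\SO_5$. By Lemma \ref{hom}, the action of $T^2$ makes $P_0$ a marked solution through $z_{Y_0}$. Hence $\tilde f$ induces an equivariant covering $Z_0\to Z_{Y_0}$.

Let $Y_r$, $0\le r\le1$, be a path in $\cU_d$ starting at $Y_0$. Applying Lemma \ref{reeb} finitely many times, we extend this covering to a continuous family of equivariant coverings $j_r:Z_0\to Z_{Y_r}$. We use them to pull back $Y$, $\lambda$ and $k$ to $Z_0$ and to $\hat P$.

\begin{proposition}\label{sphere}
For every $r$ there are a linear surjection $\varrho:\ft^3\to\ft$ and a $T^3$-invariant $\g$-valued $1$-form $e=(\kappa,\theta)$ on $\hat P$ with the following properties.
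\begin{enumerate}
\item The kernel of $\varrho$ is spanned by a field $\xi_w$ with all $w_j>0$, depending continuously on $r$. It also spans the kernel of $e$.
\item $e(\zeta)=k(\varrho\zeta)$ for all $\zeta\in\ft^3$.
\item The equations (\ref{sys}) hold, and (\ref{forms}) defines a $T^3$-invariant transverse nearly K\"ahler structure on $(S^7,\xi_w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Z=Z_{Y_r}$. At $z=(x,k)\in Z$, let $\pi_z:\g\to\ft$ be the left inverse of $k$ which vanishes on $k(\ft)^\perp$. Let $\alpha_z:T_zZ\to k(\ft)^\perp$ be the inverse of $a\mapsto V_a(z)$. On a marked solution we then have
\[
e=\alpha+k\gamma,\qquad\text{where }\gamma=\pi e .
\]
The marking preserves $\gamma$, and $\gamma(Z_\tau)=\tau$. So $d\gamma$ is the pull-back of a closed $\ft$-valued $2$-form $F$ on $Z$. In the notation of Theorem \ref{cartan},
\[
F=d\pi\wedge\alpha+\pi\,C(\alpha\wedge\alpha).
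\]
This shows that $F$ is globally defined, and that $j_r^*F$ is continuous in $r$. Since $\gamma$ is $\SU_3$-invariant, so is $F$, and
\begin{equation}\label{mom}
d\bigl(\pi(A)\bigr)=-V_A\lrcorner F\qquad\text{for } A\in\su_3 .
\end{equation}

Let $\gamma_0$ be an $\SU_3$-invariant connection form on the $T^3$-bundle $\hat P\to Z_0$. As $\hat P$ is $2$-connected, the components of $d\gamma_0$ form a basis of $H^2(Z_0,\RM)$. Hence
\[
j_r^*F=\varrho\,d\gamma_0+d\beta
\]
for a unique linear map $\varrho:\ft^3\to\ft$, continuous in $r$, and some $\ft$-valued $1$-form $\beta$ on $Z_0$. By averaging, we take $\beta$ to be $\SU_3$-invariant. On $\hat P$ we now define
\[
\gamma=\varrho\gamma_0+\beta,\qquad e=\alpha+k\gamma .
\]
Then $d\gamma=F$, the form $e$ is $T^3$-invariant and $\SU_3$-equivariant, and (2) holds.

Let $A^\#$ be the fundamental vector field of $A\in\su_3$ on $\hat P$. By (\ref{mom}), the function $\gamma(A^\#)-\pi(A)$ is constant. It defines an $\mathrm{Ad}$-invariant linear map $\su_3\to\ft$, which must vanish. It follows that
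\begin{equation}\label{vert}
e(A^\#)=(A,0).
\end{equation}
At a point over $z_{Y_r}$ and for $A\in\ft$, the vector $A^\#$ is tangent to the $T^3$-orbit. So (\ref{vert}) and (2) show that $\varrho$ is onto. Its kernel is a line $\RM\xi_w$, which is also the kernel of $e$. By (\ref{vert}) again, $\xi_w$ is nowhere tangent to the fibres of $\hat P\to S^7$. Thus it has no zeros on $S^7$, and no $w_j$ vanishes. For $r=0$ the form $F$ is a curvature form of $P_0\to Z_0$, so $\xi_w$ is the Hopf field. By continuity, the $w_j$ can be taken positive for all $r$. This proves (1).

Consider a local leaf space of $\xi_w$ in $\hat P$. It submerses to $Z$ and carries the form $\gamma$, which is a coframe on the fibres and satisfies $d\gamma=F$. If $\beta'$ is a local primitive of $F$, then $\gamma=\beta'+d\tau$ for a $\ft$-valued function $\tau$. This function and the projection identify the leaf space locally with $Z\times\ft$. The same description holds for a marked solution. The two are therefore locally isomorphic over $Z$ by a map which preserves $\gamma$, and hence $e$. So (\ref{sys}) holds on $\hat P$. By (\ref{vert}), the forms (\ref{forms}) descend to $S^7$, where they are $\xi_w$-basic. This proves (3).
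\end{proof}

\section{Nearly K\"ahler structures on weighted projective spaces}

\subsection{The weights of the flow}
Given $(s,t)\in\cU_d$, let $\hat s,\hat t$ be the unique positive numbers with
\begin{equation}\label{hat}
s+\hat s=t+\hat t,\qquad s\,\hat s\,t\,\hat t=1 .
\end{equation}
For diagonal $Y$ we have $M=\diag(M_1,M_2,M_3)$ with $M_1=\Phi_s+\Phi_t$, $M_2=-\Phi_s$ and $M_3=-\Phi_t$. Substituting (\ref{hat}) into (\ref{phi}) and its derivatives gives
\begin{equation}\label{mi}
\begin{aligned}
\Phi&=\tfrac12\bigl(s^2+\hat s^2+t^2+\hat t^2\bigr),\\
M_1&=(s+\hat s)(s-\hat t)\bigl(1/s+1/t\bigr),\\
M_2&=(\hat s-s)\,\hat t\,\bigl(1/s+1/\hat t\bigr),\\
M_3&=(\hat t-t)\,\hat s\,\bigl(1/\hat s+1/t\bigr).
\end{aligned}
\end{equation}

\begin{proposition}\label{weights}
If $Y_r=(s,t)$, then the weights $w_j$ of Proposition \ref{sphere} are, up to order and a common factor,
\begin{equation}\label{w}
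\frac1{\hat s}+\frac1{\hat t},\qquad \frac1s+\frac1t,\qquad \frac1s+\frac1{\hat t},\qquad \frac1{\hat s}+\frac1t .
\end{equation}
\end{proposition}

\begin{proof}
Write $Y=Y_r$. We first assume that $M_1M_2M_3\ne0$ at $Y$. Let $C_j\subset S^7$ be the coordinate circles and $S_{jl}$ the coordinate $3$-spheres.

At a point of $\hat P$ over $z_Y$ all the $v_\tau$ vanish. By Proposition \ref{sphere}(2), its image in $S^7$ has a one-dimensional $T^3$-orbit. It thus lies on a coordinate circle, which after renumbering we call $C_1$. The isotropy algebra of $C_1$ is mapped isomorphically onto $\ft$ by $\varrho$. By (\ref{kill}), it acts on the normal space with the three weight planes $\CM e_i$. These are therefore the normal spaces of $C_1$ in the three spheres $S_{1j}$. Fix $i$, and let $S_{1j}$ be the sphere corresponding to $\CM e_i$.

Choose $K=\xi_c\in\ft^3$ with $\varrho K=-iM(Y)$. The pairs $e(K)$ and $(-iM,i\lambda)$ both satisfy (\ref{kill}), and they agree over $z_Y$. Hence they agree everywhere. In particular, $K$ is proportional to $\xi_w$ exactly where $\lambda=0$, and at such points it rotates the transverse space with speeds given by the eigenvalues of $M$.

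We now follow the flow line of $V_{(0,e_i)}$ through $z_Y$. Along it, the matrix $Y$ stays diagonal and $\lambda=\ell e_i$ with $\ell$ real. The equations (\ref{sys}) become
\[
\dot Y=2\ell\,(e_ie_i^*)^\circ,\qquad \dot\ell=-M_i .
\]
This is the motion of a particle on a line in the strictly convex proper potential $\Phi$. It starts at rest, and it next comes to rest at the other point $Y'$ of the line with $\Phi(Y')=\Phi(Y)$. For $i=1,2,3$ the line is given by fixing $t-s$, $t$ or $s$ respectively. So (\ref{mi}) shows that
\[
Y'=(\hat t,\hat s),\qquad Y'=(\hat s,t),\qquad Y'=(s,\hat t)
\]
in the three cases. In each case $M_i(Y')$ and $M_i(Y)$ have opposite signs.

Lift this flow line to $\hat P$ and project it to $S^7$. Let $\zeta\ne0$ be an element of the isotropy algebra of $C_1$ with $(\varrho\zeta)e_i=0$. By (\ref{kill}), $v_{\varrho\zeta}$ vanishes along the curve, so $\zeta$ is proportional to $\xi_w$ there. The connected component of this locus which contains $C_1$ is $S_{1j}$. Hence the curve stays in $S_{1j}$. Since $M_i(Y)\ne0$, the field $K$ is proportional to $\xi_w$ on $S_{1j}$ only along $C_1$ and $C_j$. The curve therefore ends on one of these circles. It cannot end on $C_1$, because the eigenvalue of $M$ in the direction of $S_{1j}$ has changed sign.

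Modulo $\xi_w$, the field $K$ rotates $S_{1j}$ around $C_1$ with speed $|c_j-c_1w_j/w_1|$, and around $C_j$ with speed $|c_1-c_jw_1/w_j|$. Taking the quotient, we find
\[
\frac{w_j}{w_1}=\left|\frac{M_i(Y)}{M_i(Y')}\right| .
\]
By (\ref{mi}), for $i=1,2,3$ this ratio equals the second, third and fourth number in (\ref{w}) respectively, divided by the first.

The points with $M_1M_2M_3\ne0$ are dense in $\cU_d$. Near any $Y_r$, Lemma \ref{reeb} and the construction of $\varrho$ extend the line $\RM\xi_w$ continuously to a neighbourhood in $\cU_d$. The general case follows by continuity.
\end{proof}

\begin{lemma}\label{onto}
Let $w_1,\ldots,w_4$ be positive real numbers with $w_1+w_2=w_3+w_4$. Then $w$ is proportional to the quadruple (\ref{w}) for exactly one $(s,t)\in\cU_d$.
\end{lemma}

\begin{proof}
The positive solutions of the linear equations which equate (\ref{w}) with $w$ are
\begin{equation}\label{x}
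1/\hat s=x,\qquad 1/s=w_3-w_1+x,\qquad 1/\hat t=w_1-x,\qquad 1/t=w_4-x,
\end{equation}
where $\max(0,w_1-w_3)<x<\min(w_1,w_4)$. This interval is non-empty, since $w_4-(w_1-w_3)=w_2>0$. On it, $s+\hat s-t-\hat t$ decreases strictly from $+\infty$ to $-\infty$, so it has exactly one zero. A unique rescaling then gives $s\,\hat s\,t\,\hat t=1$.
\end{proof}

\subsection{The cones of Acharya and Witten}
For positive integers $w_j$, the weighted projective space $\CP^3(w)$ is the orbifold quotient of $S^7$ by the flow of $\xi_w$. We can now state our main result.

\begin{theorem}\label{main}
Let $w_1,\ldots,w_4$ be positive real numbers with $w_1+w_2=w_3+w_4$. Then $(S^7,\xi_w)$ carries a transverse nearly K\"ahler structure, invariant under a linear $3$-torus which contains the flow.

If the $w_j$ are integers, $\CP^3(w)$ is thus a nearly K\"ahler orbifold with an effective $2$-torus of automorphisms. The cone over its regular part has restricted holonomy $G_2$.
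\end{theorem}

\begin{proof}
Take the point $(s,t)$ given by Lemma \ref{onto} and join it to $Y_0$ in $\cU_d$. Propositions \ref{sphere} and \ref{weights} give the structure, after a permutation of the coordinates of $\CM^4$.

It remains to determine the holonomy. If it were a proper subgroup of $G_2$, the cone would locally have a non-zero parallel vector field \cite{bg2}. Such a field lies in the nullity of the curvature, and it cannot be everywhere radial. There would then be a point and a vector $a\ne0$ with $W(ab^*)=0$ for all $b\in\CM^3$.

Choose a frame at this point in which $Y\in\cU_d$. By (\ref{comm}), for $j=2,3$ the entries $(1,j)$ and $(j,1)$ of $W(X)$ are those of $X$ multiplied by
\[
\frac{\partial_1H-\partial_jH}{y_1-y_j}=-\frac{H}{y_1-y_j}\Bigl(\frac1s+\frac1t+\frac1{y_1-y_j}\Bigr)\ne0 .
\]
Taking $b=e_1$ gives $a_2=a_3=0$, and taking $b=e_2$ gives $a_1=0$. This is a contradiction.
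\end{proof}

\begin{corollary}\label{aw}
For all coprime positive integers $p$ and $q$, the orbifold $\CP^3(p,p,q,q)$ carries a nearly K\"ahler structure whose Lie algebra of automorphisms contains $\su_2\oplus\mathfrak u_1$. The cone over it has holonomy $G_2$. Away from the vertex, its singularities are of type $A_{p-1}$ and $A_{q-1}$, along the cones over two disjoint $2$-spheres.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $w=(p,q,p,q)$. Along the two spheres, the local groups are cyclic of orders $p$ and $q$. They preserve the $\SU_3$-structure and fix a plane, so they lie in $\SU_2$.

For $p=q=1$ we have $Y=Y_0$, and the structure is the homogeneous one. Let $p\ne q$. By (\ref{x}) we have $s=\hat s$ and $t\ne\hat t$, so $s$ differs from both $t$ and $\hat t$. Thus $Y$ has simple eigenvalues and, by (\ref{mi}), $\ker M=\CM e_2$. The kernel of $df$ at $(Y,0)$ is therefore $\ft\oplus\CM e_2$.

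By Theorem \ref{cartan}(3), these symmetries extend to the quotient of $\hat P$ by the flow of $\xi_w$, which is a simply connected manifold. They form a four-dimensional Lie algebra of automorphisms of a compact Riemannian orbifold, so this algebra is of compact type. It is not abelian, because $\ft$ is its own centralizer. Hence it is $\su_2\oplus\mathfrak u_1$.
\end{proof}

\begin{remark}\rm
For $w=(p,q,p,q)$, the parameter $x$ in (\ref{x}) is
\[
x=\tfrac18\Bigl(3(p+q)-\sqrt{9(p+q)^2-32pq}\,\Bigr).
\]
The circle which fixes the two singular spheres lies in the torus of Theorem \ref{main}. Dividing by its subgroup of order $n$ gives cones with singularities $A_{np-1}$ and $A_{nq-1}$. This covers the case of two stacks of branes whose multiplicities are not coprime.
\end{remark}

\end{document}
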